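\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{cmctheorem}{Spectral Criterion}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\def\cmc/{\textsc{cmc}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\D}{\mathcal D}
\newcommand{\Pk}{\mathcal P_k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Genus-zero surfaces with noncoplanar ends]
{Minimal and constant mean curvature surfaces\\ of genus zero with noncoplanar ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete, almost embedded minimal surfaces of genus zero
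and finite total curvature, with any number of ends and no assumption of
symmetry: they correspond to tuples of horospheres in hyperbolic space,
and all of them are nondegenerate.  For mean curvature one, we show that
a genus-zero surface with unduloid ends is almost embedded exactly when
its Dirac operator has no spectrum in $(-1,1)$.
\end{abstract}

\maketitle

A complete surface of constant mean curvature~$H$ in $\R^3$ is often best
pictured as a junction at which several surfaces of revolution meet.  These
are Delaunay unduloids in the case $H=1$, which we call \cmc/, and catenoids
in the minimal case $H=0$.  The two cases belong together, since the
junction of a \cmc/ surface can shrink to a point, and then a minimal
surface appears under magnification.

In both cases the natural class of surfaces goes back to
Alexandrov~\cite{al}; we use the definition of~\cite{cr,gks1}.  Let $\Sigma$
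be a closed connected surface.  A proper immersion~$f$ of
$\Sigma\smallsetminus\{p_1,\dots,p_k\}$ with embedded ends is \emph{almost
embedded} if $\Sigma$ bounds a compact three-manifold~$W$ such that $f$
extends to a proper immersion of $W\smallsetminus\{p_1,\dots,p_k\}$.  We
write $\nu$ for the unit normal pointing into~$W$.  Such a surface is a
\emph{$k$-unduloid} if $H=1$ with respect to~$\nu$, and a \emph{$k$-noid} if
it is minimal with finite total curvature.  In this paper both terms will
imply genus zero and $k\ge3$ labelled ends.

Korevaar, Kusner and Solomon~\cite{kks} proved that the ends of a
$k$-unduloid converge to unduloids, and that a $k$-unduloid has a mirror
symmetry if it is \emph{coplanar}, meaning that the axes of its ends lie in
one plane.  This is automatic for $k=3$.  Gro\ss e-Brauckmann, Kusner and
Sullivan~\cite{gks0,gks1} applied a conjugate surface construction to one
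half of the surface, and so classified the case $k=3$ by spherical triples.
Cos\'{\i}n and Ros~\cite{cr} classified coplanar $k$-noids by immersed planar
polygons, and the classification of coplanar $k$-unduloids followed
in~\cite{gks2,gkkrs}.

All of these results start from the mirror plane.  But the coplanar surfaces
have only $2k-3$ parameters, while the full moduli spaces have formal
dimension $3k-6$~\cite{kmp,pr}.  The remaining surfaces, whose
classification is the problem raised at the end of~\cite{gks0}, have been
known through constructions, such as the gluing theorems
of~\cite{kap,mp,tra}.  In the minimal case Kato, Umehara and
Yamada~\cite{kuy} reduced the period problem to algebraic equations and
solved them for almost all fluxes, without deciding which solutions are
almost embedded.  To our knowledge it has been open, for each $k\ge4$,
whether the space of $k$-noids is connected and whether it is a manifold.

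Here we classify all $k$-noids.  The classifying objects are horospheres in
hyperbolic three-space.  In the upper half-space model, a horosphere is
given by its center $p\in\C$ on the sphere at infinity and its Euclidean
diameter~$r$.  We call two labelled $k$-tuples of horospheres
\emph{equivalent} if they differ by an orientation-preserving isometry,
followed by moving all the horospheres through the same distance.  The
latter operation multiplies the diameters by a common factor.  Let $\Pk$ be
the space of $k$ distinct labelled points in the Riemann sphere, up to
M\"obius transformations.

\begin{maintheorem}
Up to orientation-preserving similarities, $k$-noids are classified by the
equivalence classes of $k$-tuples of horospheres with distinct centers.  The
centers $p_m$ are the punctures of the conformal structure, and $2/r_m$ is
the factor by which the Gauss map stretches lengths at~$p_m$.  The moduli
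space of $k$-noids up to Euclidean motions is thus homeomorphic to
$\Pk\times\R^k$, a connected manifold of dimension $3k-6$.
\end{maintheorem}

The surface can be written down from its horospheres.  Identify $\R^3$ with
the imaginary quaternions and $\C$ with the span of $1$ and~$\qi$, and form
the quaternionic Hermitian matrix
\begin{equation}\label{eq:A}
  A_{ml}=\qj\,\frac{\sqrt{r_mr_l}}{p_l-p_m}\quad(m\ne l),\qquad A_{mm}=0.
\end{equation}
Let $v\in\HH^k$ be an eigenvector for the \emph{largest} eigenvalue of~$A$.
Then the $k$-noid is
\begin{equation}\label{eq:explicit}
  f=\int\bar\psi\,\qk\,dz\,\psi,\qquad
  \psi(z)=\sum_{m=1}^k\frac{\sqrt{r_m}}{z-p_m}\,v_m ,
\end{equation}
and its $m$th end is asymptotic to a catenoid of necksize (waist
circumference) $4\pi|v_m|^2$.  No period problem is left to solve, and no
branch points occur.

A $k$-noid is \emph{nondegenerate} if it has no nonzero Jacobi field
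decaying faster than $1/|f|$ on every end.  This was known for coplanar
$k$-noids~\cite{cr}, and for generic surfaces in their component
(see~\cite[\S2]{tra}).  Mazzeo and Pacard~\cite[Thm.~1]{mp} proved that each
nondegenerate $k$-noid with catenoidal ends is a limit, smoothly on compact
sets, of dilated $k$-unduloids which are regular points of their moduli
space.  In genus zero their hypothesis can now be dropped.

\begin{corollary}
Every $k$-noid is nondegenerate.  Hence every $k$-tuple of horospheres with
distinct centers describes the limiting junction of a family of
$k$-unduloids with small necksizes.
\end{corollary}

We do not determine the whole moduli space for $H=1$.  However, the
principle behind the Main Theorem, that almost embeddedness singles out an
extreme eigenvalue, does hold for \cmc/ surfaces with arbitrary necksizes.

\begin{cmctheorem}
Let $M$ be a properly immersed \cmc/ surface of genus zero with finitely
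many ends, each smoothly asymptotic to an unduloid.  Then $M$ is almost
embedded if and only if the Dirac operator of its metric, for the spin
structure inherited from the sphere, has no spectrum in $(-1,1)$.
\end{cmctheorem}

Thus almost embeddedness of such a surface can be read from its metric.  The
difficulty of recognizing this property in surfaces produced by loop group
methods is pointed out in~\cite{gks1,gks2}.

After two preparatory sections, we prove the Main Theorem in three steps.
To define the classifying map, we show that a $k$-noid must come from the
largest eigenvalue of~$A$.  Here the solid~$W$ takes over the role of the
mirror plane, through an inequality of Hijazi and Montiel~\cite{hm} which
descends from Witten's proof of the positive mass theorem~\cite{wit}.
Injectivity follows because the largest eigenvalue is always simple.  For
surjectivity we move the horospheres and check that almost embeddedness
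cannot be lost.  The last two sections contain the proofs of the Corollary
and the Spectral Criterion.

\section{Spinors}

We recall the spinor representation~\cite{ks,fri} in the quaternionic form
of~\cite{kpp}.  We write $\ip ab=\Re(\bar ab)$, and often use that
$\qj c=\bar c\,\qj$ and $\qk c=\bar c\,\qk$ for $c\in\C$.

Let $f$ be an immersion with unit normal~$\nu$.  We use conformal
coordinates $z=x+\qi y$ for which the frame $(\nu,f_y,f_x)$ is positively
oriented.  Locally there is a nowhere zero quaternion-valued
function~$\psi$, unique up to sign, with
\begin{equation}\label{eq:spinor}
  df=\bar\psi\,\qk\,dz\,\psi,\qquad \nu=\psi^{-1}\qi\,\psi .
\end{equation}
That is, $f_x=\bar\psi\qk\psi$ and $f_y=\bar\psi\qj\psi$.  On passing to a
coordinate~$w$, the function $\psi$ is multiplied on the left by
$\sqrt{dz/dw}$.  A quaternion-valued object which transforms in this way is
a \emph{spinor}.  In particular, a spinor $\phi$ on $\C$ is smooth at
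$\infty$ when $z\phi(z)$ is a smooth function of~$1/z$.  Replacing $\psi$ by
$\psi c$, for a nonzero $c\in\HH$, rotates and dilates~$f$.

Let $\D=\qj(\partial_x+\qi\partial_y)$.  This operator is elliptic and
formally symmetric, it commutes with right multiplication by constants, and
\begin{equation}\label{eq:holo}
  \D(h\phi)=\bar h\,\D\phi\qquad\text{for holomorphic } h .
\end{equation}
Differentiating~\eqref{eq:spinor} gives
$\partial_xf_y-\partial_yf_x=2\Im(\bar\psi\,\D\psi)$ and
$f_{xx}+f_{yy}=2\Im(\bar\psi\,\qi\,\D\psi)$.  Hence a nowhere zero spinor
comes locally from an immersion exactly when
\begin{equation}\label{eq:dirac}
  \D\psi=\rho\psi\quad\text{with $\rho$ real,}\qquad
  \text{and then}\quad\rho=H|\psi|^2 .
\end{equation}

On a given immersed surface, any other spinor can be written as
$\psi\lambda$ for a quaternion-valued function~$\lambda$.  The product rule
gives $\D(\psi\lambda)=|\psi|^2\psi\,D\lambda$, where
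\begin{equation}\label{eq:L}
  D=L+H,\qquad
  L\lambda\;dA=(f_y\lambda_x-f_x\lambda_y)\,dx\wedge dy
  =-df\wedge d\lambda=d(df\,\lambda).
\end{equation}
The operator $D$ is the Dirac operator of the induced metric.  It is
symmetric with respect to~$dA$, and by~\eqref{eq:holo} with $h=\qi$ it
anticommutes with left multiplication by~$\nu$.  Therefore the pointwise
orthogonal splitting $\lambda=\lambda_++\lambda_-$, with
$\lambda_\pm=\frac12(\lambda\pm\nu\lambda\qi)$, satisfies
$D(\lambda_\pm)=(D\lambda)_\mp$.

Suppose now that the surface is closed and $H\ge0$.  Call a smooth
$\lambda$ \emph{admissible} if $|D\lambda|$ (or equivalently $|L\lambda|$)
is bounded by a multiple of~$H$, and for such $\lambda$ set
\begin{equation}\label{eq:q}
  q(\lambda)=\int_{H>0}\Big(\frac{|D\lambda|^2}H-H|\lambda|^2\Big)dA
  =\int_{H>0}\Big(\frac{|L\lambda|^2}H+2\ip{L\lambda}\lambda\Big)dA .
\end{equation}
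We have $q(\lambda)=q(\lambda_+)+q(\lambda_-)$.  Right multiplication
by~$\qj$ exchanges the two types and preserves~$q$, so the sign of~$q$ can
be tested on functions $s=s_+$.  If such an $s$ is admissible, and $\Lambda$
is any smooth function with $\Lambda_+=s$, then
\[
  \int\ip{L\Lambda}\Lambda
  =\int\big(2\ip{Ds}{\Lambda_-}-H|s|^2-H|\Lambda_-|^2\big).
\]
The integrand on the right vanishes where $H=0$.  Elsewhere we complete the
square, using $Ds-H\Lambda_-=(L\Lambda)_-$, and find
\begin{equation}\label{eq:square}
  q(s)=\int\ip{L\Lambda}\Lambda+\int_{H>0}\frac{|(L\Lambda)_-|^2}H .
\end{equation}

The next lemma is due to Hijazi and Montiel~\cite{hm} when $H>0$.  We repeat
their argument because we must allow $H$ to vanish, and because we need the
remainder terms.

\begin{lemma}\label{le:reilly}
Consider a closed, almost embedded surface with $H\ge0$.  For each
admissible $s=s_+$ there is a smooth $\Lambda\colon W\to\HH$ with
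$\Lambda_+=s$ on the boundary and
\[
  q(s)=\int_W|\nabla\Lambda|^2+\int_{H>0}\frac{|(L\Lambda)_-|^2}H .
\]
In particular, $q(\lambda)\ge0$ for all admissible~$\lambda$.
\end{lemma}

\begin{proof}
Give $W$ the flat metric pulled back from~$\R^3$.  Its Dirac operator is
$D_W=\sum e_a\partial_a$, for any orthonormal basis $e_1,e_2,e_3$ of
$\Im\HH$.  By~\cite[\S6]{hm}, on any compact spin manifold with boundary the
problem $D_W\Lambda=0$, $\Lambda_+=s$ (the MIT bag boundary condition) has a
unique smooth solution.  Now
\[
  |\nabla\Lambda|^2-|D_W\Lambda|^2
  =\sum_{a\ne b}\partial_a\ip\Lambda{e_ae_b\,\partial_b\Lambda}.
\]
At a boundary point the outer normal is $-\nu$, and if $e_1,e_2$ are tangent
there then~\eqref{eq:L} reads $L=-\nu(e_1\partial_1+e_2\partial_2)$.  So the
divergence theorem gives $\int_W|\nabla\Lambda|^2=\int\ip{L\Lambda}\Lambda$,
and we substitute this in~\eqref{eq:square}.
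\end{proof}

\section{Capping the ends}\label{se:caps}

Let $f$ be a proper immersion of a $k$-punctured sphere, with unit
normal~$\nu$.  Assume that each end is either an embedded minimal end of
finite total curvature, or is asymptotic to an unduloid with $\nu$ pointing
towards the axis.  For large $R_0$, the set $\{|f|\ge R_0\}$ consists of $k$
embedded annuli~$E_m$.  Each of them meets every sphere $\{|X|=R\}$ with
$R\ge R_0$ transversely in a single curve.  The \emph{solid end} $V_m$ is
the closure of that component of $\{|X|\ge R_0\}\smallsetminus E_m$ into
which $\nu$ points.

A \emph{cap} is an embedded disk in $V_m\cap\{|X|>R_0\}$ which meets $E_m$
exactly in its boundary, an essential curve of~$E_m$, and which smoothly
continues the part of the surface inside this curve.  Replacing the outer
part of each end by a cap gives an immersed sphere, the \emph{capped
surface}.

\begin{lemma}\label{le:caps}
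The surface $f$ is almost embedded with inward normal~$\nu$ if and only if
the capped surface is.
\end{lemma}

\begin{proof}
Suppose the capped surface bounds an immersed solid.  Along each cap, attach
the unbounded piece which that cap cuts from~$V_m$.  The result is a
properly immersed manifold bounded by~$f$.  It has $k$ ends, each a product
of a closed disk and a ray, so it is a compact manifold with $k$ boundary
points removed.

Conversely, let $F$ extend $f$ as in the definition.  On $\{|F|\ge R_0\}$
the proper function $|F|$ has no critical points, and neither does its
restriction to the boundary.  So this set is a product of a compact surface
and a ray.  Its components correspond to the ends $p_1,\dots,p_k$ of the
solid, and thus each contains exactly one~$E_m$.  A level set of $|F|$ in
such a component is a compact connected surface, immersed in a sphere, whose
boundary is one embedded curve.  Adding the spherical disk on the other side
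of this curve yields a connected covering of the sphere, which must be
trivial.  Hence $F$ maps the component diffeomorphically to~$V_m$, and we
can cut it off along the cap.
\end{proof}

For a minimal end we choose the cap as follows.  Regard the limit $\nu_m$
of~$\nu$ as vertical.  The end is a graph with at most logarithmic
growth~\cite{sch}, and $V_m$ lies above it.  Shrunk by a large factor~$R$,
the end becomes the graph of a function $u_R(\xi)$, which tends to zero
smoothly on compact subsets of $\R^2\smallsetminus\{0\}$ as $R\to\infty$.

Fix a smooth closed convex surface of revolution whose underside over
$|\xi|\le4$ is the graph of $\eta(|\xi|)$, with $\eta=0$ on $[0,1]$ and
$\eta'>0$ on $(1,4]$, and which has $H>0$ away from this flat unit disk.
Fix also a cutoff function $\chi(\xi)$ equal to $1$ for $|\xi|\le2$ and to
$0$ for $|\xi|\ge3$.  Remove the flat disk, replace $\eta$ by
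$\eta+\chi u_R$, and dilate back by~$R$.  We call the result the \emph{cap
of size~$R$}.

For large $R$ this cap has $H>0$ in its interior.  Away from the annulus
$1\le|\xi|\le2$ this follows from the convergence of~$u_R$.  On the annulus,
write the mean curvature of a graph $w$ as $a^{ij}(\nabla w)w_{ij}$, with
$a^{ij}$ smooth and positive definite.  Since $u_R$ is minimal, and the
Hessian of $\eta$ has eigenvalues $\eta''\ge0$ and $\eta'/|\xi|$, the shrunk
cap satisfies
\begin{equation}\label{eq:Hcap}
\begin{split}
  H&=a^{ij}(\nabla\eta+\nabla u_R)\,\eta_{ij}
   +\big(a^{ij}(\nabla\eta+\nabla u_R)-a^{ij}(\nabla u_R)\big)(u_R)_{ij}\\
   &\ge\big(c-o(1)\big)\,\eta'
\end{split}
\end{equation}
with a fixed $c>0$.  The construction depends continuously on the end, and a
single $R$ serves for any compact family of ends.

\section{The classifying map}\label{se:class}

For a minimal surface, \eqref{eq:dirac} says that $\psi=s_1+s_2\qj$ with
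$s_1$ and $s_2$ holomorphic, and~\eqref{eq:spinor} is the Weierstrass
representation
\[
  df=-2\Re(s_1s_2\,dz)\,\qi+\big(\overline{s_1^2\,dz}-s_2^2\,dz\big)\qk .
\]
A complete minimal surface of genus zero and finite total curvature is
conformally a sphere with punctures $p_1,\dots,p_k$, which we place in~$\C$.
Its Weierstrass forms are meromorphic, and an end is embedded exactly when
their highest pole there has order two~\cite{jm,sch}.  In that case $\psi$
is single-valued near the puncture, with a simple pole.  So the surfaces
with embedded ends come from the spinors
\begin{equation}\label{eq:psi}
  \psi=\sum_m(z-p_m)^{-1}a_m,\qquad 0\ne a_m\in\HH,
\end{equation}
which have no zeros on the Riemann sphere and for which $df$ has no periods.

To compute the periods, let $C$ be the matrix with zero diagonal and
$C_{ml}=\qj(p_l-p_m)^{-1}$.  It is Hermitian, because its entries are
imaginary and change sign when $m$ and $l$ are exchanged.  (The underlying
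complex skew matrix was used by Kusner and Schmitt~\cite{ks} for surfaces
with planar ends, and equations equivalent to~\eqref{eq:period} below appear
in~\cite{kuy}.)  For $\alpha\in\HH^k$ put $\phi=\sum(z-p_m)^{-1}\alpha_m$.
In terms of $\zeta=z-p_m$ we have
\[
  \phi=\zeta^{-1}\alpha_m+\beta_m+O(\zeta),\qquad
  \psi=\zeta^{-1}a_m+b_m+O(\zeta),
\]
where $\beta_m=\qj(C\alpha)_m$ and $b_m=\qj(Ca)_m$.  Since
$\bar\zeta^{-1}\qk=\qk\zeta^{-1}$ and $\qk\qi=\qj$, the residue theorem
gives
\begin{equation}\label{eq:residue}
  \oint_{p_m}\bar\psi\,\qk\,dz\,\phi
  =2\pi\big(\bar a_m\qj\beta_m+\bar b_m\qj\alpha_m\big)
  =2\pi\Big(\overline{(Ca)_m}\,\alpha_m-\bar a_m(C\alpha)_m\Big).
\end{equation}
Taking $\phi=\psi$, we see that the periods vanish exactly when
\begin{equation}\label{eq:period}
  (Ca)_m=\kappa_ma_m\quad\text{with $\kappa_m$ real},\qquad m=1,\dots,k .
\end{equation}
In this case $\psi=(\zeta^{-1}+\kappa_m\qj)a_m+O(\zeta)$, and so
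\begin{equation}\label{eq:end}
\begin{split}
  \nu&=a_m^{-1}\big(\qi+2\kappa_m\zeta\qk\big)a_m+O(|\zeta|^2),\\
  df&=\bar a_m\big(\qk\,\zeta^{-2}d\zeta-2\kappa_m\qi\,d\log|\zeta|\big)a_m+O(1).
\end{split}
\end{equation}
Thus the Gauss map stretches lengths at $p_m$ by $2|\kappa_m|$.  If
$\kappa_m\ne0$, the end is catenoidal with necksize
$4\pi|\kappa_m||a_m|^2$.

So far we have not used almost embeddedness.

\begin{proposition}\label{pr:top}
For a $k$-noid, every $\kappa_m$ is positive.  If $r_m=1/\kappa_m$, then the
matrix $A$ of~\eqref{eq:A} has largest eigenvalue~$1$, and
$v_m=a_m/\sqrt{r_m}$ is an eigenvector for it.
\end{proposition}

\begin{proof}
Take any $\alpha\in\HH^k$, define $\phi$ as above, and let
$\lambda=\psi^{-1}\phi$.  This function is smooth on the whole Riemann
sphere, with value $\lambda_m=a_m^{-1}\alpha_m$ at~$p_m$.  On the $k$-noid
it satisfies $L\lambda=0$, because $\D\phi=0$ and $H=0$.

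Close the ends with caps of size~$R$.  By Lemma~\ref{le:caps} the capped
surface is almost embedded, and it has $H\ge0$.  Define $\lambda_R$ to be
$\lambda$ on its minimal part.  On the $m$th cap, transfer $\lambda$ from
the end to the underside by vertical projection, set
$\lambda_R=\lambda_m+\chi\cdot(\lambda-\lambda_m)$ there, and continue by
the constant~$\lambda_m$.

Consider this cap shrunk by the factor~$R$.  For $1\le|\xi|\le4$, the
coordinate $\zeta$ and its $\xi$-derivatives are $O(1/R)$, so
$\lambda_R-\lambda_m$ is $O(1/R)$ in~$C^1$.  For $1\le|\xi|\le2$ the cap
differs from the end by $\eta\nu_m$, so~\eqref{eq:L} gives
$L\lambda_R\,dA=-\nu_m\,d\eta\wedge d\lambda$ there.  With~\eqref{eq:Hcap},
this shows $|L\lambda_R|=O(H/R)$ on the whole shrunk cap.  In particular
$\lambda_R$ is admissible, and the integrals of $|L\lambda_R|^2/H$ and of
$\ip{L\lambda_R}{\lambda_R-\lambda_m}$ over the shrunk cap are $O(R^{-2})$.
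Both integrals scale like length, so on the actual cap they are $O(1/R)$.

The remaining term in~\eqref{eq:q} is found from Stokes' theorem.  By
\eqref{eq:L}, \eqref{eq:residue} and~\eqref{eq:period},
\[
  \int_{\text{cap}}L\lambda_R\,dA=\oint_{p_m}df\,\lambda
  =2\pi\,\bar a_m\big(\kappa_m\alpha_m-(C\alpha)_m\big).
\]
We take the inner product with $\lambda_m$, use $a_m\lambda_m=\alpha_m$, and
sum over the caps.  Lemma~\ref{le:reilly} then gives
\[
  0\le\lim_{R\to\infty}q(\lambda_R)
  =4\pi\sum_m\Big(\kappa_m|\alpha_m|^2-\ip{\alpha_m}{(C\alpha)_m}\Big).
\]
So $\operatorname{diag}(\kappa)-C$ is positive semidefinite.  None of its
off-diagonal entries vanishes, and hence its diagonal entries $\kappa_m$ are
positive.  Multiplying on both sides by $\operatorname{diag}(\sqrt r)$ shows
that no eigenvalue of $A$ exceeds~$1$, while~\eqref{eq:period} says that
$Av=v$.
\end{proof}

By~\eqref{eq:end}, a M\"obius change of coordinate~$g$ multiplies $r_m$ by
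$|g'(p_m)|$.  This is also how the diameter of a horosphere centered at
$p_m$ transforms.  Orientation-preserving similarities of~$\R^3$ change
neither $p_m$ nor~$r_m$.  We can therefore define the \emph{classifying map}
by sending a $k$-noid to the class of the horospheres $(p_m,r_m)$.

\section{Injectivity}

The next proposition plays the part of a Perron--Frobenius theorem for the
matrix~$A$.  When the $p_m$ are real, $A$ is $\qj$ times a weighted Hilbert
matrix, whose spectrum was studied by Preissmann and L\'ev\^eque~\cite{pl}.

\begin{proposition}\label{pr:simple}
Let $p_1,\dots,p_k\in\C$ be distinct, let $r_1,\dots,r_k>0$, and let $v\ne0$
be an eigenvector for the largest eigenvalue $\mu$ of~$A$.  Then no entry of
$v$ vanishes, and the spinor $\psi$ of~\eqref{eq:explicit} has no zeros on
the Riemann sphere.  Moreover $\mu>0$, and its eigenspace is~$v\HH$.
\end{proposition}

\begin{proof}
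Since $A$ anticommutes with left multiplication by~$\qi$, its spectrum is
symmetric about zero.  Hence $\mu$ is the operator norm of~$A$, which is
positive.  Put $a_m=\sqrt{r_m}\,v_m$.  The eigenvalue equation says that the
constant term of $\psi$ at $p_m$ is $b_m=(\mu/r_m)\,\qj a_m$.  In
particular, if $v_m=0$ then $\psi$ is regular at $p_m$ and vanishes there.
So for the first two claims it suffices to exclude a point $z_0$ of the
Riemann sphere at which the spinor $\psi$ is regular and zero.

Given such a point, let $h(z)=1/(z-z_0)$, or $h(z)=z$ if $z_0=\infty$.  Let
$I$ be the set of indices with $v_m\ne0$; then $z_0\ne p_m$ for $m\in I$.
We have
\[
  h\psi=\sum_{m\in I}(z-p_m)^{-1}h(p_m)\,a_m ,
\]
since the two sides have the same poles and tend to zero at infinity.
Define $w_m=h(p_m)v_m$ for $m\in I$, and $w_m=0$ otherwise.  Comparing
constant terms at~$p_m$ gives, for $m\in I$,
\[
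  (Aw)_m=-\sqrt{r_m}\;\qj\big(h(p_m)b_m+h'(p_m)a_m\big)
  =\big(\mu\,\overline{h(p_m)}-r_m\,\qj\,h'(p_m)\big)v_m .
\]
As $\C$ and $\qj\C$ are orthogonal, it follows that
\[
  |Aw|^2\ge\mu^2|w|^2+\sum_{m\in I}r_m^2\,|h'(p_m)|^2|v_m|^2>\mu^2|w|^2 .
\]
This is impossible, because $\mu$ is the norm of~$A$.

Finally, an eigenspace of quaternionic dimension greater than one would
contain a nonzero vector with first entry zero.
\end{proof}

Now suppose two $k$-noids have equivalent horospheres.  After a M\"obius
change of coordinate they have the same punctures, and their diameters
differ by a common factor.  The two matrices $A$ differ by the same factor.
Both have largest eigenvalue~$1$ by Proposition~\ref{pr:top}, so the factor
is~$1$.  By Proposition~\ref{pr:simple} the two spinors are $\psi$ and
$\psi c$ for some nonzero quaternion~$c$.  Thus the surfaces differ by an
orientation-preserving similarity, and the classifying map is injective.

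\section{Surjectivity}

It is a familiar principle that mean convexity prevents the loss of almost
embeddedness; see for instance~\cite{hks} for surfaces in the three-sphere.
We prove the version we need.

\begin{lemma}\label{le:deform}
Let $f_t$, $0\le t\le1$, be immersions of a closed connected
surface~$\Sigma$, with unit normals~$\nu_t$, depending continuously on $t$
in the smooth topology.  Suppose each $f_t$ has $H\ge0$ and contains no open
piece of a plane.  If $f_0$ is almost embedded with inward normal~$\nu_0$,
then $f_1$ is almost embedded with inward normal~$\nu_1$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that all principal curvatures $\sigma_i$ of all the
$f_t$ satisfy $\delta|\sigma_i|<1$.  We claim that whenever $f_t$ bounds a
solid~$W$, the inward normal segments embed $\Sigma\times[0,\delta)$ in~$W$.

Otherwise the largest width of an embedded collar is some $d<\delta$.  The
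normal map extends to $\Sigma\times[0,d]$ and is a local diffeomorphism
there.  The image of a point at level~$d$ cannot be the image of a point at
a lower level, since then nearby points would contradict injectivity on
$\Sigma\times[0,d)$.  In particular it is not on~$\partial W$.  By
maximality of~$d$, two distinct points at level~$d$ must have the same
image.  Near that image, two sheets of the parallel surface bound disjoint
regions, so they are tangent and their normals point at each other.  With
respect to these normals, twice the mean curvature of each sheet is
\[
  \sum_i\frac{\sigma_i}{1-d\sigma_i}
  =2H+\sum_i\frac{d\sigma_i^2}{1-d\sigma_i}\ge0 .
\]
By the strong maximum principle the sheets coincide locally and are minimal.
Then $\sigma_1=\sigma_2=0$ on an open set, contrary to hypothesis.  This
proves the claim.

Enlarge $W$ by an outer collar $\Sigma\times(-\delta,0]$.  If $|t'-t|$ is
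less than a constant independent of~$t$, then $f_{t'}$ is, after
reparametrization, a normal graph over~$f_t$ of height less than~$\delta$.
This graph is embedded in the enlarged solid and bounds a compact region on
the side of~$\nu_{t'}$.  So $f_{t'}$ is almost embedded, and finitely many
such steps lead from $t=0$ to $t=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take any distinct $p_m\in\C$ and any $r_m>0$, and multiply the $r_m$ by a
common factor so that $A$ has largest eigenvalue~$1$.  By
Proposition~\ref{pr:simple}, the spinor in~\eqref{eq:explicit} has the
form~\eqref{eq:psi} and has no zeros.  It satisfies~\eqref{eq:period} with
$\kappa_m=1/r_m$.  So it defines a complete minimal immersion with $k$
embedded catenoidal ends, of necksizes $4\pi|v_m|^2$.  We must show that
this immersion is almost embedded with inward normal $\psi^{-1}\qi\psi$.

At least one $k$-noid exists: Cos\'{\i}n and Ros~\cite{cr} give one for each
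convex $k$-gon, the regular one corresponding to the surface of Jorge and
Meeks~\cite{jm}.  The space of all data $(p_m,r_m)$ is connected, so we can
join the data of this $k$-noid to ours by a path, normalized to have largest
eigenvalue~$1$ throughout.  This eigenvalue is simple, so we can choose
eigenvectors continuously along the path.  By Proposition~\ref{pr:top} we
may start with the eigenvector of the given $k$-noid.

We obtain a path of minimal immersions, which we close with caps of one
large size~$R$.  The capped surfaces have $H\ge0$ and no open planar pieces.
By Lemma~\ref{le:caps} the first of them is almost embedded, and by
Lemma~\ref{le:deform} so is the last.  Applying Lemma~\ref{le:caps} again
shows that our immersion is a $k$-noid.  Hence the classifying map is
surjective, with inverse~\eqref{eq:explicit}.

The moduli space is topologized by convergence of the punctures, together
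with smooth convergence of conformal parametrizations away from them.  The
residues $a_m$ (up to a common sign) and hence the $r_m$ are continuous in
this topology.  Conversely, a simple eigenspace depends continuously on the
matrix.  So the classifying map and the sum of the necksizes together give a
homeomorphism from the moduli space onto the product of $(0,\infty)$ with
the space of classes of horospheres.  Fixing three of the centers, and
measuring each $r_m$ in the round metric of the Riemann sphere, identifies
the latter space with $\Pk\times\R^{k-1}$.
\end{proof}

\section{Nondegeneracy}

As in~\cite{mr,cr}, we use the fact that in genus zero a bounded Jacobi
field has a conjugate.

\begin{proof}[Proof of the Corollary]
The Jacobi equation $\Delta u+|d\nu|^2u=0$ is conformally invariant, and on
a $k$-noid its coefficients extend smoothly to the Riemann sphere.  Let $u$
be a solution decaying faster than $1/|f|$.  Then $u$ extends smoothly too,
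and since $|f|$ is comparable to $1/|\zeta|$, both $u$ and $du$ vanish at
each~$p_m$.

The components of $\nu$ solve the same equation.  Hence the equations
\[
  \omega_x=u\nu_y-u_y\nu,\qquad \omega_y=u_x\nu-u\nu_x
\]
describe a closed one-form on the sphere, and define a smooth function
$\omega$ with values in $\Im\HH$.  Put $\lambda=u+\omega$.  Using
$f_x\nu=f_y$ and $f_y\nu=-f_x$, we find
\[
  f_y\lambda_x-f_x\lambda_y=u\,(f_x\nu_x+f_y\nu_y)=2Hu\,|f_x|^2 ,
\]
that is,
\begin{equation}\label{eq:jacobi}
  L\lambda=2Hu .
\end{equation}
Since $H=0$, the spinor $\phi=\psi\lambda$ is holomorphic, with at most
simple poles at the punctures.  Both $du$ and $d\omega$ vanish at~$p_m$, so
$\lambda=\lambda(p_m)+O(|\zeta|^2)$.  The first two Laurent coefficients of
$\phi$ are therefore $\alpha_m=a_m\lambda(p_m)$ and
$\beta_m=b_m\lambda(p_m)$, which gives $(C\alpha)_m=\kappa_m\alpha_m$.  By
Propositions~\ref{pr:top} and~\ref{pr:simple}, $\alpha=ac$ for a
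quaternion~$c$.  So $\lambda$ is constant.  Its real part $u$ vanishes at
the punctures, and hence everywhere.

All ends are catenoidal by Proposition~\ref{pr:top}, so the second statement
follows from the Main Theorem and the theorem of Mazzeo and Pacard quoted
above.
\end{proof}

\section{Mean curvature one}

When $H>0$, the form $q$ can be written in terms of $\phi=\psi\lambda$ as
\[
  Q_\rho(\phi)=\int\big(\rho^{-1}|\D\phi|^2-\rho|\phi|^2\big)\,dx\,dy .
\]
This expression makes sense for any conformal metric $\rho^2|dz|^2$, and its
Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
  \D(\rho^{-1}\D\phi)=\rho\phi .
\end{equation}
The computation in Proposition~\ref{pr:simple} has the following
counterpart.

\begin{lemma}\label{le:divide}
Let $\phi\not\equiv0$ solve $\D\phi=\rho\phi$, with $\rho>0$, on a domain in
the Riemann sphere.  Suppose $\phi$ vanishes at~$z_0$, and let $h$ be a
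M\"obius function with its pole there.  Then $h\phi$ is locally Lipschitz
and is not a weak solution of~\eqref{eq:EL}.  For each real Lipschitz
function $\theta$ of compact support,
\[
  Q_\rho(\theta h\phi)=\int\rho^{-1}|h|^2|\nabla\theta|^2|\phi|^2\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Take $z_0=0$.  The equation gives $\phi_x+\qi\phi_y=0$ at this point, so
$\phi=zc+O(|z|^2)$ for some $c\in\HH$, and $h\phi$ is Lipschitz.  Away
from~$z_0$, \eqref{eq:holo} gives $\rho^{-1}\D(h\phi)=\bar h\phi$, and
\[
  \D(\bar h\phi)=\rho h\phi+2\,\qj\,\overline{h'}\,\phi .
\]
The last term does not vanish identically, so~\eqref{eq:EL} fails.  Finally,
\[
  \D(\theta h\phi)=\bar h\,(\theta\rho+\qj\theta_x-\qk\theta_y)\,\phi
\]
has squared norm $|h|^2(\theta^2\rho^2+|\nabla\theta|^2)|\phi|^2$.
\end{proof}

We first apply this to the capped surfaces.

\begin{lemma}\label{le:closed}
An immersed sphere with $H>0$ and $q\ge0$ is almost embedded with inward
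normal~$\nu$.
\end{lemma}

\begin{proof}
For any conformal metric $\rho^2|dz|^2$ on the Riemann sphere, $\rho^{-1}\D$
is a self-adjoint elliptic operator on spinors, with the norm given by
$\int\rho|\phi|^2$.  It has no kernel by Liouville's theorem, and its
spectrum is symmetric by~\eqref{eq:holo}.  So if $\mu$ is its least positive
eigenvalue, then $Q_{\mu\rho}\ge0$.  Suppose an eigenspinor $\phi$ for $\mu$
had a zero.  Lemma~\ref{le:divide} with $\theta=1$ would give
$Q_{\mu\rho}(h\phi)=0$.  Then $h\phi$ would minimize $Q_{\mu\rho}$ without
solving its Euler--Lagrange equation.  Hence these eigenspinors have no
zeros, and so they form a single quaternionic line.

Parametrize the given sphere conformally, and join its metric
$\rho_1^2|dz|^2$, where $\rho_1=H|\psi|^2$, to that of the unit sphere by
$\rho_t=(1-t)\rho_0+t\rho_1$.  As the multiplicity is constant, we can
choose eigenspinors $\psi_t$ for~$\mu_t$ continuously.
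By~\eqref{eq:dirac} they define immersed spheres with $H>0$.  Both the unit
sphere (by Lemma~\ref{le:reilly}) and the given sphere have $q\ge0$, so
$\mu_0=\mu_1=1$ and their own spinors lie in these eigenspaces.  Thus, up to
similarities, our path runs from the unit sphere to the given one, and
Lemma~\ref{le:deform} applies.
\end{proof}

\begin{proof}[Proof of the Spectral Criterion]
On each end of $M$ let $t$ be a linear coordinate along the axis, increasing
outwards, such that the bulges of the asymptotic unduloid lie at the
integers.  (On a cylinder any circle counts as a bulge.)  At a bulge, an
unduloid can be closed in either direction by a convex cap of revolution
with $H>0$ lying inside it.  The solid end of $M$ is the image of the solid
unduloid under a diffeomorphism which tends smoothly to the identity as
$t\to\infty$.  Shifting~$t$, we may assume that the images of the caps at
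all integers $t\ge-1$ have $H>0$.

Let $\Sigma_n$ be $M$ with every end capped at $t=n+3$.  Let $N_{m,n}$ be
the part $-1\le t\le n+3$ of the $m$th end, capped on both sides; this is an
embedded sphere with $H>0$.  The existence of the caps shows that the spin
structure induced on $M$ is the one inherited from the sphere.  As $M$ is
complete, $D$ is essentially self-adjoint, and the spectral condition means
that
\begin{equation}\label{eq:gap}
  q(\lambda)=\int_M\big(|D\lambda|^2-|\lambda|^2\big)\,dA\ge0
  \qquad\text{for all compactly supported }\lambda .
\end{equation}
If $M$ is almost embedded, then so are the $\Sigma_n$,
and~\eqref{eq:gap} follows from Lemma~\ref{le:reilly}.

Conversely, assume~\eqref{eq:gap}, and suppose $M$ is not almost embedded.
By Lemmas~\ref{le:caps} and~\ref{le:closed}, for each large $n$ there is a
function $s_n=(s_n)_+$ on $\Sigma_n$ with $q(s_n)<0$.  From these we will
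extract a solution which contradicts Lemma~\ref{le:divide}.  Below, $B$
denotes positive constants independent of $n$ and~$l$, and $\|\cdot\|_U$ is
the Sobolev $H^1$ norm on~$U$.  Let $K$ be the compact part of $M$ bounded
by the curves $t=2$, and let $U_{m,l}$ be the part $l\le t\le l+2$ of the
$m$th end.  For $s=s_+$ put
\[
  e_K(s)=\min_{c\in\HH}\|s-c_+\|_K^2,\qquad
  e_{m,l}(s)=\min_{c\in\HH}\|s-c_+\|_{U_{m,l}}^2 .
\]

\smallskip\noindent\emph{Step 1: the ends.}
For $s=s_+$ on $N_{m,n}$ we claim
\begin{equation}\label{eq:coercive}
  \sum_{l=1}^n e_{m,l}(s)\le B\,q(s).
\end{equation}
Let $\Lambda$ be given by Lemma~\ref{le:reilly}.  Let $U'$ be the annulus
$l-1\le t\le l+3$, let $T$ be an inner collar of $U'$ of small fixed width,
and let $c$ be the mean of $\Lambda$ over~$T$.  The Poincar\'e and trace
inequalities give $\int_{U'}|\Lambda-c|^2\le B\int_T|\nabla\Lambda|^2$.  On
$U'$ we have $s-c_+=(\Lambda-c)_+$ and
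$D(s-c_+)=(L\Lambda)_-+(\Lambda-c)_-$.  So the interior estimate for $D$
yields
\[
  e_{m,l}(s)\le B\Big(\int_T|\nabla\Lambda|^2+\int_{U'}|(L\Lambda)_-|^2\Big).
\]
The constants are uniform because the end is asymptotically periodic.  The
sets $T$ and $U'$ have bounded overlap as $l$ varies, so summing
gives~\eqref{eq:coercive}.

\smallskip\noindent\emph{Step 2: functions constant at infinity.}
Let $\mathcal C$ be the space of smooth $s=s_+$ on $M$ which, far out on
each end, agree with $c_+$ for some constant $c$ depending on the end.  Such
an $s$ extends over the caps of $\Sigma_n$ for large~$n$, and equals
$\Lambda_+$ for some $\Lambda$ which is constant far out on each end.
By~\eqref{eq:square}, the value $q(s)$ on $\Sigma_n$ is independent of~$n$.

We claim $q\ge0$ on~$\mathcal C$.  Choose real cutoff functions $\theta_j$
of compact support, equal to $1$ on larger and larger sets, with
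$\int|d\theta_j|^2\to0$.  For constant $c$ we have
$L(\theta_jc)=(L\theta_j)c$, where $L\theta_j$ is imaginary of norm
$|d\theta_j|$; in particular $\ip{L(\theta_jc)}{\theta_jc}=0$.
So~\eqref{eq:square}, applied to $\theta_j\Lambda$, shows that
$q(\theta_js)\to q(s)$.  The claim now follows from~\eqref{eq:gap}.

\smallskip\noindent\emph{Step 3: cutting.}
On $\Sigma_n$ we have $Dc_\pm=Hc_\mp$ for each constant~$c$, so $c_+$ lies
in the null space of the bilinear form associated with~$q$.  Fix $l$ with
$0\le l\le n$.  On the $m$th end let $c$ realize $e_{m,l}(s_n)$, and let
$\sigma_m$ be $s_n-c_+$ multiplied by a fixed cutoff which rises from $0$ at
$t=l$ to $1$ at $t=l+1$.  This function is supported on the $m$th end and
its cap, so we may also regard it as a function on~$N_{m,n}$.  The remainder
$s_n'=s_n-\sum_m\sigma_m$ defines an element of~$\mathcal C$.

In the mixed term $q(s_n',\sigma_m)=q(s_n'-c_+,\sigma_m)$, the integrand is
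supported in $l\le t\le l+1$.  So this term is at most $Be_{m,l}(s_n)$ in
absolute value.  Expanding $q(s_n)<0$, we obtain
\begin{equation}\label{eq:cut}
  q(s_n')+\sum_mq(\sigma_m)<B\sum_me_{m,l}(s_n).
\end{equation}
By Steps 1 and~2, each term on the left is nonnegative.

\smallskip\noindent\emph{Step 4: the limit.}
First take $l=0$ in~\eqref{eq:cut}.  Since $e_{m,0}\le e_K$, we see that
$e_K(s_n)>0$.  Subtracting some $c_+$ from $s_n$ and scaling, we may assume
$\|s_n\|_K^2=e_K(s_n)=1$.  Then~\eqref{eq:coercive}, applied to
the~$\sigma_m$, gives
\begin{equation}\label{eq:sum}
  \sum_m\sum_{l=0}^ne_{m,l}(s_n)\le B .
\end{equation}
On the overlap of $U_{m,l}$ and $U_{m,l+1}$, the mean of $\nu$ has norm
bounded away from~$1$, so $|c|$ is bounded by a fixed multiple of the $L^2$
norm of~$c_+$.  Hence the constants realizing $e_{m,l}$ and $e_{m,l+1}$
differ by at most $B(e_{m,l}^{1/2}+e_{m,l+1}^{1/2})$.  Summing these
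differences and using~\eqref{eq:sum} with the Cauchy--Schwarz inequality, we
get
\begin{equation}\label{eq:growth}
  \|s_n\|_{U_{m,l}}^2\le B\,(l+1),\qquad 0\le l\le n .
\end{equation}
So a subsequence converges, weakly in $H^1$ on compact sets, to a function
$s=s_+$ on $M$ which obeys the same bounds.

Next use~\eqref{eq:sum} to choose $l$ between $n/2$ and $n$ with
$\sum_me_{m,l}(s_n)\le B/n$, and cut there instead.  Now~\eqref{eq:cut}
gives $q(s_n')\le B/n$.  Let $\tau=\tau_+$ be supported in a fixed compact
set, on which $s_n'=s_n$ for large~$n$.  The Cauchy--Schwarz inequality for
$q$ on~$\mathcal C$ gives
\[
  q(s_n,\tau)^2\le q(s_n')\,q(\tau)\le\frac Bn\,\|\tau\|_M^2 .
\]
Therefore $D^2s=s$, and $s$ is smooth.  Now take $\tau=\theta^2(s_n-s)$,
where $\theta$ is a real cutoff equal to $1$ near~$K$.  We find
$q\big(s_n-s,\theta^2(s_n-s)\big)\to0$.  Since $s_n\to s$ locally in~$L^2$,
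this gives $\int\theta^2|D(s_n-s)|^2\to0$, and hence $\|s_n-s\|_K\to0$.  So
$e_K(s)=1$.  It follows that $\lambda=s+Ds$, which has $\lambda_+=s$, is a
nonconstant solution of $D\lambda=\lambda$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Subtracting a constant, we may assume that $\lambda$ vanishes at some point
$z_0\in M$.  By~\eqref{eq:growth}, we still have
$\int_{U_{m,l}}|\lambda|^2\le B(l+1)$.  Since $M$ has genus zero, it is
conformally a domain in the Riemann sphere, and Lemma~\ref{le:divide}
applies to $\phi=\psi\lambda$ with $\rho=|\psi|^2$.  The function $h$ is
bounded far out on the ends.  Let $\theta_j$ equal $2-\log t/\log j$ for
$j\le t\le j^2$ on each end, continued by $1$ inside and by $0$ outside.
Then
\[
  Q_\rho(\theta_jh\phi)=\int_M|h|^2|d\theta_j|^2|\lambda|^2\,dA
  \le\frac B{(\log j)^2}\sum_{l=j}^{j^2}\frac{l+1}{l^2}\longrightarrow0 .
\]
By~\eqref{eq:gap} the form $Q_\rho$ is nonnegative on compactly supported
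spinors.  The Cauchy--Schwarz inequality then shows that $h\phi$ is a weak
solution of~\eqref{eq:EL}, contradicting Lemma~\ref{le:divide}.
\end{proof}

For $k=3$ our space $\Pk\times\R^k$ is an open three-ball, as is the moduli
space of triunduloids~\cite{gks0,gks1}.  For general~$k$, Mazzeo, Pacard and
Pollack~\cite{mpp} showed that every conformal type in $\Pk$ is realized by
a $k$-unduloid.  It is natural to conjecture that the moduli space of
$k$-unduloids is again $\Pk\times\R^k$.  The first obstacle is
nondegeneracy.  When $H=1$, the right side of~\eqref{eq:jacobi} no longer
vanishes, and the spectral gap alone does not force $\lambda$ to be
constant.

\end{document}
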